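\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Cotor}{Cotor}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\spec}{sp}
\let\H\relax
\DeclareMathOperator{\H}{H}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Wbb}{\mathbb{W}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\mf}{\mathfrak{m}}
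\newcommand{\Ff}{\mathfrak{F}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Pb}{\overline{\mathcal{P}}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Xc}{\mathcal{X}}

\begin{document}
\title{Nilpotent Galois Groups of Fields:\\ a Formal Description up to Class Five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a field which contains a primitive $n$th root of unity, and let $\gf_i(K)$ be the $i$th graded piece of the mod-$n$ central descending series of its absolute Galois group.
Kummer theory describes $\gf_1(K)$, and a theorem of Topaz embeds $\gf_2(K)$ in a group of functions on $K\smallsetminus\{0,1\}$.
For $i\leq5$ and $n$ prime to $i!$, we construct an explicit and functorial embedding of $\gf_i(K)$ in a group of functions on tuples of elements of $K$, with no further hypothesis on $K$.
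The main step is a mod-$p$ analogue, in weights at most five, of Goncharov's universality conjecture for multiple polylogarithms.
We also show that functions of $d$ variables cannot describe $\gf_i(K)$ once $i\geq 2d+2$.
\end{abstract}

\maketitle

\section{Introduction}

The mod-$n$ central descending series cuts an absolute Galois group $\Gal(K)$ into layers $\gf_1(K),\gf_2(K),\ldots$.
When $K$ contains a primitive $n$th root of unity, the first two layers can be written down without leaving $K$.
Kummer theory identifies $\gf_1(K)$ with $\Hom(K^\times,\Z/n)$.
{\sc Topaz} \cite{Top} deduced from the Merkurjev-Suslin theorem that $\gf_2(K)$ embeds, functorially in $K$, in the group of functions $K\smallsetminus\{0,1\}\to(\Z/n)^2$, and he computed the functions attached to commutators and to $n$th powers.

The deeper layers have mostly been approached through Galois cohomology; see {\sc Karagueuzian-Labute-Min\'a\v{c}} \cite{KLM} and {\sc Min\'a\v{c}-Pasini-Quadrelli-T\^an} \cite{MPQT}.
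The guiding conjecture, due to {\sc Positselski-Vishik} \cite{PV}, is that mod-$p$ Milnor K-theory is a Koszul algebra.
{\sc Positselski} \cite{Pos} proved it for local and global fields, and the recent preprint \cite{ETC} obtains it for fields whose maximal pro-$p$ Galois group is finitely generated.
The conjecture predicts the relations in the layers, but it does not supply functions which separate their elements.

Candidates for such functions come from the theory of polylogarithms.
The first coordinate of Topaz's embedding is a Galois analogue of the dilogarithm, and Galois analogues of all multiple polylogarithms were studied by {\sc Wojtkowiak} \cite{Woj}.
With rational coefficients, {\sc Goncharov} \cite{Gon95} conjectured that multiple polylogarithms account for all mixed Tate motives over a field.
This universality conjecture was recently proved for number fields by {\sc Kupers-Rudenko-Sierra} \cite{KRS2}.
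For arbitrary fields, the closest results concern polylogarithmic complexes in weights three and four; see {\sc Rudenko} \cite{Rud21}, {\sc Kupers-Rudenko-Sierra} \cite{KRS1} and {\sc Goncharov-Rudenko} \cite{GR}.
These results hold modulo torsion, so they do not apply to the groups $\gf_i(K)$.

In this note we prove that multiple polylogarithms describe $\gf_i(K)$ for all $i\leq5$ and all fields $K\supset\mu_n$, provided that $n$ is prime to $i!$.
The proof treats all fields at once.
We show that Chern classes become exact in a de Rham complex with polylogarithmic coefficients, an idea which goes back to the higher logarithms of {\sc Hain-MacPherson} \cite{HM}.
We then use algebraic K-theory to show that any cohomology of this complex, regarded as a functor on fields, would be detected by a Chern class.

One would like the same result for all $i$ and all $n$, and we do not prove this.
Small primes are lost to the factorials in the Chern classes.
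The bound $i\leq5$ comes from Lemma \ref{lem:cobracket}, for which we have no substitute in weight six.

\subsection{Notation and the Main Theorem}
Put $\Lambda=\Z/n$.
Let $K$ be a field of characteristic prime to $n$, with a fixed primitive $n$th root of unity $\omega\in K$.
For $G=\Gal(K)$ set $G^{(1)}=G$ and $G^{(i+1)}=[G,G^{(i)}]\cdot(G^{(i)})^n$, and write $\gf_i(K)=G^{(i)}/G^{(i+1)}$.
The commutator $g^{-1}h^{-1}gh$ makes $\bigoplus_i\gf_i(K)$ a graded Lie ring, and $n$th powers induce maps $(\bullet)^\pi:\gf_i(K)\to\gf_{i+1}(K)$.
For odd $n$, one obtains in this way a Lie algebra over $\Lambda[\pi]$ which is topologically generated in degree one.
We use $\omega$ to identify $\gf_1(K)$ with $\Hom(K^\times,\Lambda)$, and we put $\sigma(0)=0$ for $\sigma\in\gf_1(K)$.

Let $\Wbb_K$ be the set of words $a=(a_1,\ldots,a_j)$, $j\geq0$, with letters in $K^\times$.
Put $a_0=0$, and let $a^{(r)}$ be the word obtained by deleting the $r$th letter.
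The group $\Fun(\Wbb_K,\Lambda)$ of all functions is profinite, and we denote by $\mathbf1$ the characteristic function of the empty word.
For $\sigma\in\gf_1(K)$, define an operator $E(\sigma)$ on this group by
\begin{equation}\label{eq:E}
(E(\sigma)\varphi)(a)=j\,\sigma(\omega)\,\varphi(a)+\sum_{r=1}^{j}\sigma(a_r-a_{r-1})\,\varphi(a^{(r)})-\sum_{r=1}^{j-1}\sigma(a_r-a_{r+1})\,\varphi(a^{(r)}).
\end{equation}
The two sums are those of the differential equation for iterated integrals \cite{Gon05}.
Let $\Ff_{K,i}$ be the closed subgroup of $\Fun(\Wbb_K,\Lambda)$ generated by the functions
\[ [\cdots[E(\sigma_1),E(\sigma_2)],\ldots,E(\sigma_j)]\,\mathbf1,\qquad 1\leq j\leq i,\quad \sigma_r\in\Hom(K^\times,\Lambda). \]
These functions are supported on words of length at most $i$.
Operators carry the topology of pointwise convergence.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $K$ and $\omega$ be as above, with $n$ odd.
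The rule \eqref{eq:E} extends uniquely to continuous homomorphisms $E:\gf_i(K)\to\End(\Fun(\Wbb_K,\Lambda))$, $i\geq1$, such that:
\begin{enumerate}
\item $E([u,v])=E(u)E(v)-E(v)E(u)$.
\item $E(u^\pi)=E(u)$.
\end{enumerate}
If $i\leq5$ and $n$ is prime to $i!$, then
\[ \Omega_K:\gf_i(K)\longrightarrow\Ff_{K,i},\qquad \Omega_K(u)=E(u)\mathbf1, \]
is an isomorphism.
For a field extension $L|K$, the map $\gf_i(L)\to\gf_i(K)$ corresponds to restriction of functions from $\Wbb_L$ to $\Wbb_K$.
\end{theorem}

For $i=1$ this is Kummer theory.
For $i=2$ one finds $\Omega_K(\sigma^\pi)(x)=\sigma(x)$ and
\begin{align*}
\Omega_K([\sigma,\tau])(1,x)&=\sigma(x)\tau(1-x)-\sigma(1-x)\tau(x),\\
\Omega_K([\sigma,\tau])(x)&=\sigma(\omega)\tau(x)-\sigma(x)\tau(\omega).
\end{align*}
These are the formulas of \cite{Top} for odd $n$, up to the sign of the last one.
That sign depends on the side on which Galois groups act; ours act on the left.

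The proof also gives the conjecture of Positselski-Vishik in low weights, for all fields.

\begin{corollary}[see Theorem \ref{thm:poincare}]\label{cor:koszul}
Let $K$ contain a primitive $p$th root of unity, with $p$ an odd prime, and put $A=K^M_*(K)/p$.
If $m\leq5$ and $p>m$, then $\Tor^A_r(\Fp,\Fp)$ vanishes in weight $m$ for all $r\neq m$.
\end{corollary}

Finally, the passage from one variable to several cannot be avoided.
Theorem \ref{thm:variables} shows that $\gf_i(K)$ has no functorial description by functions of $d$ variables if $i\geq2d+2$.
In particular, functions on $K\smallsetminus\{0,1\}$ cannot describe $\gf_4(K)$ or $\gf_5(K)$.

\section{Polylogarithmic Symbols}\label{sec:symbols}

In \S\S\ref{sec:symbols}--\ref{sec:poincare} we fix an odd prime $p$.
Vector spaces are over $\Fp$, and fields contain a fixed primitive $p$th root of unity.
For a field $F$, put $V=V(F)=F^\times/p$ and $A_j=A_j(F)=K_j^M(F)/p$.
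Note that $-1$ is trivial in $V$.

Let $T(V)=\bigoplus_m V^{\otimes m}$ be the commutative Hopf algebra with the shuffle product and the deconcatenation coproduct.
We call $m$ the weight.
Let $\Gamma\subset T(V)$ be the Hopf subalgebra of symmetric tensors.
Let $\Hc_m(F)\subset V^{\otimes m}$ consist of the tensors which vanish when any two adjacent factors are multiplied in $A_2$.

For a finite set $S$, let $\tf_S$ be the graded Lie algebra with generators $t_{ab}=t_{ba}$ of degree one and relations
\[ [t_{ab},t_{cd}]=0,\qquad [t_{ab},t_{ac}+t_{bc}]=0\qquad(a,b,c,d\in S\text{ distinct}). \]
The sum of all generators is central.
For $S\subset S'$, killing the additional generators gives a homomorphism $\tf_{S'}\to\tf_S$.
For $z\notin S$ one has the standard decomposition (cf.\ \cite{Koh}), valid over any ring,
\begin{equation}\label{eq:kohno}
\tf_{S\cup\{z\}}=\Lie(S)\rtimes\tf_S.
\end{equation}
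Here $\Lie(S)$ is free on the elements $e_a=t_{za}$, and $[t_{ab},e_a]=[e_a,e_b]$, while $[t_{ab},e_c]=0$ for $c\neq a,b$.

For a finite subset $S\subset F$, put
\[ X_S=\sum_{\{a,b\}\subset S}(a-b)\otimes t_{ab}\in V\otimes\tf_S. \]
A linear form $\varphi$ on the degree $m$ part of the enveloping algebra $U(\tf_S)$ gives a tensor $(1\otimes\varphi)(X_S^m)\in V^{\otimes m}$.
This defines a map of Hopf algebras from the graded dual of $U(\tf_S)$ to $T(V)$.
Its image grows with $S$, and we denote the union of the images by $\Pc=\Pc(F)$.
This is the Hopf algebra of \emph{polylogarithmic symbols}.
The sets $S=\{0,x\}$ show that $\Gamma\subset\Pc$.
The Steinberg relation gives
\[ \{a-b,b-c\}+\{b-c,c-a\}+\{c-a,a-b\}=0, \]
so $X_S^2$ vanishes in $A_2\otimes U(\tf_S)$.
Hence $\Pc\subset\Hc$.

\begin{lemma}\label{lem:spec}
Let $F'$ be a discretely valued field with uniformizer $t$ and residue field $F$.
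Then the map $\spec:V(F')\to V(F)$, $t^ru\mapsto\bar u$, sends $\Pc(F')$ into $\Pc(F)$.
\end{lemma}
\begin{proof}
We use induction on the size of $S\subset F'$, and may assume that $\#S\geq2$.
Translating $S$, or multiplying it by a power of $t$, does not change $\spec(X_S)$.
So we may assume that $S$ is integral and that its reduction $\bar S$ has at least two elements.
Let $S_c$ be the fiber over $c\in\bar S$.
There is a homomorphism $\tf_{\bar S}\times\prod_c\tf_{S_c}\to\tf_S$, which is the natural map on $\tf_{S_c}$ and sends $t_{cc'}$ to $\sum_{a\in S_c,\,b\in S_{c'}}t_{ab}$.
It maps $X_{\bar S}+\sum_c\spec(X_{S_c})$ to $\spec(X_S)$.
Thus a specialized symbol of $S$ is a sum of products of symbols of $\bar S$ and specialized symbols of the smaller sets $S_c$.
\end{proof}

\begin{lemma}\label{lem:fibration}
Let $F'=F(t)$ and let $S\subset F$ be finite, or let $F'=F((t))$ and $S=\{0\}$.
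Let $V_0\subset V(F)$ be a subspace containing the differences of distinct elements of $S$, and let $V_1\subset V(F')$ be spanned by $V_0$ and the $t-a$, $a\in S$.
Then
\[ \Pc(F)\cap T(V_0)\longrightarrow\Pc(F')\cap T(V_1)\longrightarrow T(V_1/V_0) \]
is an extension of Hopf algebras: the second map is onto, and the first term is its algebra of coinvariants.
\end{lemma}
\begin{proof}
The symbols of $S\cup\{t\}$ lie in $T(V_1)$.
They map onto $T(V_1/V_0)$, because $U(\Lie(S))$ embeds in $U(\tf_{S\cup\{t\}})$.

For a linear form $\xi$ on $V_1$, let $\partial_\xi$ denote contraction of the last tensor factor with $\xi$.
Let $v_a$ and $\spec_a$ be the valuation and the specialization attached to $t-a$.
For a linear form $\chi$ on $V(F)$, the tame symbol shows that $v_a\otimes\chi\spec_a-\chi\spec_a\otimes v_a$ factors through $A_2(F')$.
Hence $\partial_{v_a}$ commutes with $\partial_{\chi\spec_a}$ on $\Hc(F')\cap T(V_1)$.

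Suppose that $h\in\Hc(F')\cap T(V_1)$ is killed by every $\partial_{v_a}$, so that its last factor lies in $V_0$.
For each $a\in S$, any $\xi$ can be written as $\chi\spec_a$ plus a combination of the $v_b$, $b\in S$.
Therefore $\partial_\xi h$ is again killed by every $\partial_{v_a}$.
By induction on the weight, $h\in T(V_0)$.
This applies to any coinvariant $h\in\Pc(F')\cap T(V_1)$.
Such an $h$ equals its own specialization, so it lies in $\Pc(F)$ by Lemma \ref{lem:spec}.
Conversely, the elements of $T(V_0)$ are clearly coinvariant.
\end{proof}

We now introduce the de Rham complex $\Cc=\Pc\otimes A$.
For $h=\sum h'\otimes v\in\Pc_r\subset\Pc_{r-1}\otimes V$, put $d(h\otimes\alpha)=\sum h'\otimes v\alpha$.
Since $\Pc\subset\Hc$, this makes $\Cc$ a differential graded algebra.
Its part of weight $m$ is the complex
\[ \Cc_m:\quad \Pc_m\to\Pc_{m-1}\otimes A_1\to\cdots\to\Pc_1\otimes A_{m-1}\to A_m, \]
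placed in degrees $0,\ldots,m$.
The first differential is injective for $m>0$.
We will also use the subcomplex $\Mc=\Gamma\otimes A$.

\begin{corollary}\label{cor:rigid}
The map $\Cc(F)\to\Cc(F((t)))$ is a quasi-isomorphism.
\end{corollary}
\begin{proof}
One has $A(F((t)))=A(F)\otimes\bigwedge(t)$.
The extension of Lemma \ref{lem:fibration} is split by $T(\Fp\cdot t)$, so $\Pc(F((t)))=\Pc(F)\otimes T(\Fp\cdot t)$.
The complex $T(\Fp\cdot t)\otimes\bigwedge(t)$ is acyclic in positive weights.
\end{proof}

The following Poincar\'e lemma is the heart of Theorem \ref{thm:main}.
It is proved in \S\ref{sec:poincare}.

\begin{theorem}\label{thm:poincare}
Let $1\leq m\leq5$ and $p>m$.
Then $\Cc_m(F)$ is acyclic for every field $F$ which contains a primitive $p$th root of unity.
In particular, $\Pc_m(F)=\Hc_m(F)$.
\end{theorem}

The last assertion follows from the first by induction: if $\Pc_{m-1}=\Hc_{m-1}$, then the $1$-cocycles of $\Cc_m$ are exactly the elements of $\Hc_m$.
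Corollary \ref{cor:koszul} follows as well, since $\Pc\otimes A$ is then a linear free resolution of the $A$-module $\Fp$ in weights $\leq m$.

We first compare $\Cc$ with $\Mc$.
Let $\Pb=\Pc/\Gamma_{>0}\Pc$ be the quotient Hopf algebra, and note that $\Pb_1=0$.

\begin{lemma}\label{lem:cobracket}
If $m\leq5$ and $p>m$, then the reduced coproduct $\Pb_m\to\bigoplus_{0<r<m}\Pb_r\otimes\Pb_{m-r}$ is surjective.
\end{lemma}
\begin{proof}
This is a calculation in the Lie algebras $\tf_S$, which is carried out in Appendix \ref{sec:cobracket}.
\end{proof}

\begin{proposition}\label{prop:compare}
Let $1\leq m\leq5$ and $p>m$, and assume that $\Cc_j(F)$ is acyclic for $0<j<m$.
Then $\H^s(\Mc_m(F))\to\H^s(\Cc_m(F))$ is surjective for $s=1$ and bijective for $s\geq2$.
\end{proposition}
\begin{proof}
As a left $\Pb$-comodule, $\Pc$ is cofree with coinvariants $\Gamma$ \cite[\S4]{MM}.
The coaction commutes with $d$.
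Thus $\Mc$ is quasi-isomorphic to the cobar complex of $\Pb$ with coefficients in $\Cc$.
In weight $m$, the latter has a filtration with graded pieces $B_{m-j}\otimes\Cc_j$, where $B$ is the reduced cobar complex with trivial coefficients.
The piece $j=0$ is a subcomplex, the piece $j=m$ is a quotient, and the others are acyclic.
We get a long exact sequence
\[ \H^s(B_m)\to\H^s(\Mc_m)\to\H^s(\Cc_m)\to\H^{s+1}(B_m). \]
Since $\Pb_1=0$ and $m\leq5$, the complex $B_m$ is the map of Lemma \ref{lem:cobracket}, placed in degrees $1$ and $2$.
So $\H^s(B_m)=0$ for $s\geq2$.
\end{proof}

\section{Chern Classes}\label{sec:chern}

Let $k$ be a prime field with a primitive $p$th root of unity adjoined.
Fix an infinite cardinal $\kappa$ with $\kappa^{\aleph_0}=\kappa$, as large as we please.
Let $\Fc$ be the essentially small category of infinite extensions of $k$ of cardinality at most $\kappa$; it is stable under $F\mapsto F((t))$.
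A \emph{functor} will mean a functor from $\Fc$ to vector spaces, and $\Dc$ will denote the derived category of functors.
For a diagram $X$ of simplicial sets indexed by $\Fc$, we write $\Ch(X)\in\Dc$ for its complex of mod-$p$ chains.

\subsection{Recalling Facts about K-Theory}\label{sec:facts}
Let $Y_j(F)$ be the simplicial abelian group associated with the motivic complex $\Z(j)(F)[2j]$.
Thus $\pi_dY_j(F)=\H^{2j-d}(F,\Z(j))$, which vanishes for $d<j$.
Evaluating the universal motivic Chern classes on fields gives maps $c_j:BGL\to Y_j$ in the homotopy category of diagrams.
We will use the following facts; see \cite[\S V.11 and \S VI.4]{Wei} for an account of the first three.
\begin{enumerate}
\item[(K1)] $\H^r(F,\Z/p(j))$ is naturally isomorphic to $A_r(F)$ for $0\leq r\leq j$, and it is zero otherwise. This is the norm residue theorem \cite{Voe}.
\item[(K2)] For $p\geq5$ one has $K_*(F;\Z/p)=A(F)[\beta]$, where $\beta\in K_2(F;\Z/p)$ is the Bott element. This follows from (K1) and the motivic spectral sequence.
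\item[(K3)] On the summand $A_r\beta^{j-r}$, the class $c_j$ is multiplication by $\pm(j-1)!$ and the other Chern classes vanish. This is the product formula \cite{Sou}, \cite{Wei93}.
\item[(K4)] For $F$ infinite, $\H_d(GL_N(F),\Z)\to\H_d(GL(F),\Z)$ is bijective for $d\leq N$ \cite{Sus}.
\end{enumerate}
We also write $c_m$ for the composite
\[ \Ch(BGL)\to\Ch(Y_m)\to\Z/p(m)[2m]\to A_m[m] \]
in $\Dc$, and for its restrictions to $BGL_N$ and $BSL$.

\subsection{Chern Classes in the de Rham Complex}
The next result holds in every weight.

\begin{proposition}\label{prop:chern}
For $1\leq m\leq N$, the composite $\Ch(BGL_N)\xrightarrow{c_m}A_m[m]\to\Cc_m[2m]$ is zero in $\Dc$.
\end{proposition}
\begin{proof}
Let $\Fc_N$ be the category of pairs $(F,W)$, where $F\in\Fc$ and $W$ is an $N$-dimensional $F$-vector space.
A morphism is an embedding $F\to F'$ together with an isomorphism $W\otimes_FF'\cong W'$.
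The fibers of $\Fc_N\to\Fc$ are the groupoids $BGL_N(F)$, so $R\Hom(\Ch(BGL_N),\bullet)=R\lim_{\Fc_N}(\bullet)$.
Let $\Xc$ be the diagram of projective spaces $\mathbb P(W)$ indexed by $\Fc_N$, with the Zariski topology.
Its cohomology is $R\lim_{\Fc_N}R\Gamma(\mathbb P(W),\bullet)$.

Let $\Ac_j$ be the sheaf on $\Xc$ associated with $\H^j_{\text{\'et}}(\bullet,\mu_p^{\otimes j})$.
It embeds in its generic stalk \cite{BO}.
Let $x\in\H^1(\Xc,\Ac_1)$ be the class of $\mathcal O(1)$.
The projective bundle formula says that $\H^r(\mathbb P(W),\Ac_j)=A_{j-r}(F)\,x^r$ for $r<N$, and that the higher groups vanish.
The Chern classes satisfy
\begin{equation}\label{eq:bundle}
x^N=\sum_{m=1}^N\pm c_m\,x^{N-m}.
\end{equation}
Consider the complex of sheaves $\Cc_\Xc=\Pc(F)\otimes\Ac$, with the differential of $\Cc$.
Filtering by the weight of $\Pc(F)$, we see that the projective bundle formula holds for $\Cc_\Xc$ too.
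So its hypercohomology on $\Xc$ is free over that of $\Cc$ on $\Fc_N$, with basis $1,x,\ldots,x^{N-1}$.
By \eqref{eq:bundle}, it suffices to show that $x^N$ vanishes in the hypercohomology of $\Cc_\Xc$.

Let $\Vc\subset\Ac_1$ be the subsheaf generated by $F^\times$ and the ratios of non-vanishing linear forms.
Since $\mathcal O(1)$ is locally generated by linear forms, $x$ comes from $\H^1(\Xc,\Vc)$.
Put
\[ \Qc=\Pc(F(\mathbb P(W)))\cap T(\Vc). \]
This is a sheaf of Hopf algebras which contains $\Pc(F)$, and $\Qc_1=\Vc$.
Let $\Ec=\bigoplus_r\Pc(F)\otimes\Qc_{>0}^{\otimes r}$ be the cobar complex which computes $\Cotor^{\Qc}(\Pc(F),\Fp)$.
Projecting each factor $\Qc_{>0}$ onto $\Vc$ and multiplying in $\Ac$ gives a map of complexes $\Ec\to\Cc_\Xc$, because $\Qc_2$ dies in $\Ac_2$.
The class $x^N$ comes from the top term $\Vc^{\otimes N}$ of the weight $N$ part $\Ec_N$.
It is therefore enough to prove that the stalk of $\Ec_N$ at each point $y\in\mathbb P(W)$ is acyclic.

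Work in an affine chart around $y$.
Let $\ell_\alpha$ be finitely many non-constant, pairwise non-proportional affine functions which do not vanish at $y$.
Choose an $F$-rational direction $v$ such that the $d\ell_\alpha(v)$ are non-zero and the $\ell_\alpha(y)/d\ell_\alpha(v)$ are pairwise distinct.
These conditions exclude finitely many proper subspaces, and $F$ is infinite.
Taking the last coordinate $t_{N-1}$ along $v$, we get $\ell_\alpha/d\ell_\alpha(v)=t_{N-1}-a_\alpha$.
The $a_\alpha$ are affine functions of the other coordinates, and their differences do not vanish at $y$.
Now repeat the construction with these differences.

It follows that $\Vc_y$ is a directed union of subspaces $V_{N-1}$ which admit a chain
\[ V(F)=V_0\subset V_1\subset\cdots\subset V_{N-1},\qquad V_r\subset V(F(t_1,\ldots,t_r)), \]
in which every step is as in Lemma \ref{lem:fibration}.
Put $Q_r=\Pc(F(t_1,\ldots,t_r))\cap T(V_r)$.
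The cohomology of the tensor coalgebra $T(V_r/V_{r-1})$ is $\Fp$ in degree and weight $0$, and $V_r/V_{r-1}$ in degree and weight $1$.
Each of these lies in a single weight, so it is a trivial $Q_{r-1}$-comodule.
Moreover, $\Cotor^{Q_0}(\Pc(F),\Fp)=\Fp$.
By induction, the Hochschild-Serre spectral sequence of the extension shows that $\Cotor^{Q_r}(\Pc(F),\Fp)$ lies in weights $\leq r$.
For $r=N-1$, it vanishes in weight $N$, as required.
\end{proof}

\section{The Poincar\'e Lemma}\label{sec:poincare}

Call a functor $\Theta$ \emph{rigid} if $\Theta(F)\to\Theta(F((t)))$ is bijective for all $F\in\Fc$.
By Corollary \ref{cor:rigid}, the functors $\H^s(\Cc_m)$ are rigid.
Fix a rigid functor $\Theta$.
We say that a functor $Y$ is \emph{$c$-connective} if $\Ext^e(Y\otimes Z,\Theta)=0$ for all functors $Z$ and all $e<c$.
Every functor is $0$-connective.

\begin{lemma}\label{lem:connective}
If $Y$ is $c$-connective and $0<r<p$, then $\Gamma_r\otimes Y$ is $(c+2)$-connective.
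\end{lemma}
\begin{proof}
Since $r<p$, the functor $\Gamma_r$ is a direct summand of $V\otimes\Gamma_{r-1}$.
So it suffices to treat $\Gamma_1=V$.
Let $R$ be the bar complex of the group $F^\times$, with the term of degree $0$ removed.
Thus $R_j(F)=\Fp[(F^\times)^j]$ for $j\geq1$, and $\H_1(R)=V$.
We claim that $R\Hom(R\otimes Z,\Theta)=0$ for every functor $Z$.

By taking a projective resolution, we may assume that $Z(F)=\Fp[\Hom(F_0,F)]$ with $F_0\in\Fc$.
Then $R_j\otimes Z$ is projective, being the sum of the functors represented by the residue fields of the points of $\mathbb G_{m,F_0}^j$.
So $R\Hom(R\otimes Z,\Theta)$ is the complex of cochains $f:(F^\times)^j\to\Theta(F)$, $j\geq1$, which are natural in the extension $F|F_0$.
Put
\[ (hf)(g_1,\ldots,g_{j-1})=f(t,g_1,\ldots,g_{j-1})\in\Theta(F((t)))=\Theta(F) \]
for $j\geq2$, and $hf=0$ for $j=1$.
For $g\in F^\times$, the automorphism $t\mapsto tg$ of $F((t))$ acts trivially on $\Theta$.
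Hence $f(tg_1,g_2,\ldots,g_j)=f(t,g_2,\ldots,g_j)$.
Expanding $(\delta f)(t,g_1,\ldots,g_j)$ now gives $h\delta f+\delta hf=f$, which proves the claim.

Thus the spectral sequence $E_2^{e,j}=\Ext^e(\H_j(R)\otimes Y\otimes Z,\Theta)$ converges to zero.
Its bottom row is $j=1$, and the differentials into $E^{e,1}$ start at $E^{e-j,j}$ with $j\geq2$.
These groups vanish for $e<c+2$, and therefore so does $E_2^{e,1}$.
\end{proof}

\begin{proposition}\label{prop:detect}
Let $3\leq m\leq5$ and $p>m$, and assume that $A_j$ is $(j-1)$-connective for $0<j<m$.
Let $\gamma:A_m[m]\to\Theta[d]$ be a morphism in $\Dc$ with $d\leq2m-1$.
If $\gamma\circ c_m$ vanishes on $\Ch(BGL_{2m})$, then $\gamma=0$.
\end{proposition}
\begin{proof}
By (K4), $\gamma\circ c_m$ vanishes on $\Ch(BGL)$, and hence on $\Ch(BSL)$.
Put $Y=\prod_{j=2}^pY_j$, and factor $c_m$ as
\[ \Ch(BSL)\to\Ch(Y)\to\Ch(Y_m)\to\Z/p(m)[2m]\to A_m[m]. \]
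We show that each arrow induces an injection on $\Hom_\Dc(\bullet,\Theta[d])$.
The second arrow has a section.
For the others, we check that the cone has no non-zero morphism to $\Theta[d]$.

The first arrow comes from the map $(c_2,\ldots,c_p):BSL(F)^+\to Y(F)$ of simply connected spaces.
This map is bijective on $\pi_2=K_2(F)$, so its homotopy fiber is simply connected.
By (K1)--(K3), it is surjective on mod-$p$ homotopy groups, and the kernel is the sum of the $A_r\beta^{j-r}$ with $j>p$.
So the mod-$p$ homotopy of the fiber starts in degree $p+1$, with the group $A_{p+1}$.
By the mod-$p$ Hurewicz theorem \cite{Nei} and the Serre spectral sequence, the homology of the cone starts in degree $p+2$, with the functor $A_{p+1}$.
Our hypotheses give $p+2\geq2m-1\geq d$.
Moreover, $\Hom(A_{p+1},\Theta)=0$ by Lemma \ref{lem:connective}, since $A_{p+1}$ is a quotient of $V\otimes A_p$.

For the third arrow, note that $Y_m(F)$ is a product of Eilenberg-MacLane spaces $K(B,e)$ with $e\geq m$.
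In degrees below $\min(2e,e+2p-2)$, the reduced mod-$p$ homology of $K(B,e)$ consists of $B/p$ in degree $e$ and $B[p]$ in degree $e+1$.
Thus the third arrow is bijective on reduced homology in degrees $\leq2m-1$.
Reduced chains are a direct summand of $\Ch(Y_m)$, and the cone on this summand has homology only in degrees $\geq2m>d$.

By (K1), the cone of the last arrow has homology $A_j$ in degree $2m-j+1$, for $0\leq j<m$.
The relevant groups are $\Ext^e(A_j,\Theta)$ with $e=d-2m+j-1\leq j-2$.
They vanish by assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poincare}]
By Corollary \ref{cor:rigid}, it suffices to treat fields in $\Fc$.
The complex $\Cc_1$ is the identity map of $V$.
The set $S=\{0,1,x\}$ gives $x\otimes(1-x)\in\Pc_2$, so $\Cc_2$ is acyclic by the definition of $A_2$.

Let $m\geq3$, and assume the theorem in smaller weights.
Suppose that $\Cc_m$ is not acyclic, and let $s$ be maximal such that the functor $\Theta=\H^s(\Cc_m)$ is non-zero.
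Then $s\geq1$, the functor $\Theta$ is rigid, and truncation gives a morphism $q:\Cc_m\to\Theta[-s]$ in $\Dc$.

We first show, by induction on $j$, that $A_j$ is $(j-1)$-connective for $0<j<m$.
This is trivial for $j=1$.
For $j\geq2$, Proposition \ref{prop:compare} and the acyclicity of $\Cc_j$ give an exact sequence
\[ \Gamma_{j-1}\otimes A_1\to\cdots\to\Gamma_2\otimes A_{j-2}\to\Gamma_1\otimes A_{j-1}\to A_j\to0. \]
By Lemma \ref{lem:connective}, the term $\Gamma_{j-r}\otimes A_r$ is $(r+1)$-connective for $0<r<j$.
The assertion follows by dimension shifting.

By Propositions \ref{prop:chern} and \ref{prop:detect}, applied with $d=2m-s$, the morphism $q$ vanishes on the subcomplex $A_m[-m]$.
Its restriction to $\Mc_m$ therefore factors through $\Mc_m/A_m[-m]$.
This quotient has the term $\Gamma_{m-j}\otimes A_j$ in degree $j$, for $0\leq j<m$, and
\[ \Ext^{j-s}(\Gamma_{m-j}\otimes A_j,\Theta)=0. \]
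Indeed, the exponent is negative for $j=0$, and the functor is $(j+1)$-connective for $j>0$.
Hence $q$ vanishes on $\Mc_m$, so that $\H^s(\Mc_m)\to\Theta$ is zero.
But this map is surjective by Proposition \ref{prop:compare}, a contradiction.
\end{proof}

\section{Galois Groups}

We return to the notation of the introduction, with $n$ odd and $G=\Gal(K)$.
Note that $\sigma(-1)=0$ for all $\sigma\in\gf_1(K)$.

\subsection{The Proof of Theorem \ref{thm:main} -- Construction of $\Omega_K$}
We use the Galois action on paths in the punctured line, as in \cite{Woj}.
Let $S\subset K^\times$ be finite.
Consider the fundamental group of $\mathbb A^1_{\bar K}\smallsetminus S$ at the standard tangential base point at infinity, and let $\Pi$ be the product of its maximal pro-$p$ quotients for $p\mid n$.
Each factor is free on the inertia generators $\gamma_a=\delta_a^{-1}\lambda_a\delta_a$, $a\in S$.
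Here $\delta_a$ is a path from the base point to a tangential base point at $a$, and $\lambda_a$ is the local loop given by a compatible system of roots of unity which extends $\omega$.
Choose also a path $\delta_0$ to the point $0$.

For $g\in G$ and $a\in S\cup\{0\}$, write $g(\delta_a)=\delta_af_a(g)$ with $f_a(g)\in\Pi$.
Let $\sigma\in\gf_1(K)$ be the class of $g$, and let $\theta$ be the cyclotomic character.
Then
\[ g(\gamma_a)=f_a(g)^{-1}\gamma_a^{\theta(g)}f_a(g),\qquad\theta(g)\equiv1+n\,\sigma(\omega)\pmod{n^2}. \]
Pushing paths forward along the map $t-b$ to $\mathbb G_m$ shows that, for $b\neq a$, the exponent of $\gamma_b$ in the image of $f_a(g)$ in $\Pi^{\rm ab}/n$ is $\pm\sigma(a-b)$.
The sign is universal, and we make it positive by inverting all the $\lambda_a$ if necessary.

Put $\Z_n=\prod_{p\mid n}\Z_p$ and $e_a=\gamma_a-1$.
The completion of the group ring of $\Pi$ along its augmentation ideal is $\Z_n\langle\langle e_a\rangle\rangle$.
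We identify it, via $\delta_0$, with the completed module of paths to $0$.
Then $g$ acts by $\rho(g)w=f_0(g)\cdot g(w)$.
Filter by the powers of the ideal $\mf=(n,e_a)$, with graded ring $\Lambda[\pi]\langle e_a\rangle$, where $\pi$ is the class of $n$.
Since $n$ is odd, it divides $\binom{\theta(g)}2$, and so
\begin{align*}
g(e_a)&\equiv e_a+n\,\sigma(\omega)e_a+\sum_{b}\sigma(a-b)[e_a,e_b]\pmod{\mf^3},\\
f_0(g)&\equiv1+\sum_b\sigma(b)e_b\pmod{\mf^2}.
\end{align*}
Thus $\rho(g)-1$ raises the filtration by one.
After setting $\pi=1$, its graded map acts on the coefficients of the monomials $e_{a_1}\cdots e_{a_j}$ by the rule \eqref{eq:E}.

Let $X$ and $Y$ be operators which raise the filtration by $i$ and by $j$, respectively.
The commutator of $1+X$ and $1+Y$ is $1+XY-YX$ up to terms of filtration $i+j+1$.
Similarly, $(1+X)^n$ is $1+nX$ up to terms of filtration $i+2$.
Consequently, $\rho(g)-1$ raises the filtration by $i$ for $g\in G^{(i)}$.
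Its graded map at $\pi=1$ defines a continuous homomorphism $E$ on $\gf_i(K)$ which satisfies (1) and (2), on functions of words with letters in $S$.

The group $\gf_i(K)$ is topologically generated by the elements $\pi^{i-j}[\cdots[\sigma_1,\sigma_2],\ldots,\sigma_j]$.
So $E$ is determined by \eqref{eq:E}, (1) and (2).
The right side of \eqref{eq:E} involves only subwords of $a$.
Hence the maps $E$ for varying $S$ are compatible, and they are compatible with field extensions.
This proves existence, uniqueness and functoriality, and it shows that $\Omega_K(\gf_i(K))=\Ff_{K,i}$.

\subsection{The Proof of Theorem \ref{thm:main} -- Injectivity}
The case $i=1$ is Kummer theory.
Let $2\leq i\leq5$ with $n$ prime to $i!$, and put $\bar\gf_i=\gf_i(K)/\gf_{i-1}(K)^\pi$.
Restricting $\Omega_K$ to the words of length $i$ gives a map
\[ \bar\Omega:\bar\gf_i\to\Fun((K^\times)^i,\Lambda). \]
It suffices to prove that $\bar\Omega$ is injective.
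Indeed, any $u\in\ker\Omega_K$ then has the form $w^\pi$ with $\Omega_K(w)=\Omega_K(u)=0$, and $w=0$ by induction on $i$.
Moreover, a map from a $\Z/p^r$-module to a product of copies of $\Z/p^r$ is injective as soon as it is injective modulo $p$, since an element of the kernel can then be divided by $p$ a total of $r$ times.
So fix a prime $p\mid n$.
We must show that every continuous character $\psi:\bar\gf_i\to\Fp$ is a linear combination of coordinates of $\bar\Omega$ modulo $p$.

Write $V=K^\times/p$.
First let $\chi:\bar\gf_2\to\Fp$ be a continuous character.
It defines a central extension of $\gf_1(K)$ by $\Fp$ with trivial $n$th power map, whose pullback to $G$ splits.
As $p$ is odd, the class of this extension is, up to a non-zero scalar, the cup product of the alternating form $\chi([\sigma,\tau])\in V\otimes V$; compare \cite[\S2]{Top}.
By the Merkurjev-Suslin theorem, this form lies in $\Hc_2(K)$.

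By continuity, the form $\psi([\cdots[\sigma_1,\sigma_2],\ldots,\sigma_i])$ lies in $V_0^{\otimes i}$ for a finite-dimensional subspace $V_0\subset V$.
So $\psi$ defines a linear form on the degree $i$ part of the free Lie algebra on $V_0^*$.
Let $L$ be the quotient of this Lie algebra by the annihilator of $\Hc_2(K)\cap V_0^{\otimes2}$.
The preceding paragraph, applied with $\sigma_3,\ldots,\sigma_i$ fixed, shows that $\psi$ factors through $L_i$.
By the Poincar\'e-Birkhoff-Witt theorem, it extends to $U(L)_i$, whose dual is $\Hc_i(K)\cap V_0^{\otimes i}$.
Theorem \ref{thm:poincare} now gives a finite set $T\subset K$ and a linear form $\varphi$ on $\tf_T$ such that
\[ \psi([\cdots[\sigma_1,\sigma_2],\ldots,\sigma_i])=\varphi([\cdots[X_T(\sigma_1),X_T(\sigma_2)],\ldots,X_T(\sigma_i)]), \]
where $X_T(\sigma)=\sum\sigma(a-b)t_{ab}$.

We conclude by induction on $\#T$.
After a translation, we may write $T=S\cup\{0\}$ with $S\subset K^\times$.
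By \eqref{eq:kohno}, $\tf_T$ acts on $\Fp\langle e_a\rangle$, with $\Lie(S)$ acting by left multiplication and $\tf_S$ by derivations.
The operator $X_T(\sigma)$ is the part of \eqref{eq:E} which raises length, and $\lambda\cdot1$ is the component of $\lambda\in\tf_T$ in $\Lie(S)$.
Thus $\varphi$ is the sum of a linear form on $\tf_S$ and a combination of coefficients of $\lambda\cdot1$.
On iterated commutators, these coefficients are coordinates of $\bar\Omega$ modulo $p$.
Since iterated commutators topologically generate $\bar\gf_i$, the proof of Theorem \ref{thm:main} is complete. \qed

\section{The Number of Variables}

The following bound holds for every $n\geq2$.
It is parallel to Rudenko's upper bound $\lfloor i/2\rfloor$ for the depth of multiple polylogarithms of weight $i$ \cite{Rud23}.

\begin{theorem}\label{thm:variables}
Let $d\geq1$ and $i\geq2d+2$, and put $k=\Q(\omega)$.
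There are an extension $K|k$ and a non-zero element $u\in\gf_i(K)$ whose image in $\gf_i(k(x_1,\ldots,x_d))$ vanishes for all $x_1,\ldots,x_d\in K$.
Consequently, for any set $Z$, there is no family of injections $\gf_i(K)\to\Fun(K^d,Z)$ which is compatible with field extensions.
\end{theorem}
\begin{proof}
Let $H$ be the group of upper unitriangular matrices of size $i+1$ over $\Lambda$, and denote the matrix units by $\epsilon_{rs}$.
Put $m=d+1$ and $h_r=1+\epsilon_{r,r+1}$.
Let $L$ be the function field of a faithful complex representation of $H$, and put $K=L^H$.
The subgroup $H_0$ generated by $h_1,h_3,\ldots,h_{2m-1}$ is abelian, so it acts diagonally in suitable coordinates $y_1,\ldots,y_e$.
Hence it acts on $\hat L=\Cbb((y_1))\cdots((y_e))$.
Let $v$ be the natural $\Z^e$-valued valuation of $\hat L$.
Every $v$-unit of $\hat L^{H_0}$ is an $n$th power in $\hat L^{H_0}$.

Lift each $h_r$ to $\Gal(K)$, taking the lifts of $h_1,h_3,\ldots,h_{2m-1}$ from $\Gal(\hat L^{H_0})$, and let $\tau_r\in\gf_1(K)$ be the resulting classes.
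Then the homomorphisms $\sigma_j=\tau_{2j-1}$, $1\leq j\leq m$, factor through $v$.
With brackets nested to the left, put
\[ u=\sum_{s\in\mathfrak S_m}\operatorname{sgn}(s)\,\bigl[[\sigma_{s(1)},\tau_2],[\sigma_{s(2)},\tau_4],\ldots,[\sigma_{s(m)},\tau_{2m}],\tau_{2m+1},\ldots,\tau_i\bigr]. \]
In the graded Lie ring of $H$, the bracket $[\sigma_l,\tau_{2j}]$ vanishes unless $l\in\{j,j+1\}$.
So only the identity permutation contributes there, and $u$ maps to $\epsilon_{1,i+1}\neq0$.

Now let $F=k(x_1,\ldots,x_d)\subset K$.
Since $v$ is trivial on $k$, the group $v(F^\times)$ is free of rank at most $d$.
The restrictions of $\sigma_1,\ldots,\sigma_m$ to $F^\times$ therefore lie in a $\Lambda$-module with $d$ generators.
As $u$ is multilinear and alternating in these $d+1$ elements, its image in $\gf_i(F)$ is zero.

Finally, given a compatible family of maps, the value at $(x_1,\ldots,x_d)$ of the function attached to $u$ can be computed in $F$.
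Thus $u$ and $0$ give the same function.
\end{proof}

\appendix
\section{Cobracket Calculations}\label{sec:cobracket}

Here we prove Lemma \ref{lem:cobracket}.
The calculation is a mod-$p$ version of known formulas for the cobrackets of the double polylogarithms $I_{3,1}$ and $I_{4,1}$; cf.\ \cite{GR}, \cite{CGR}.
The target is zero for $m\leq3$, so assume that $m\in\{4,5\}$.

The elements of $\Pb_2$ and $\Pb_3$ are primitive.
Their products therefore account for all symmetric tensors in the target, and it remains to treat the antisymmetric ones.

Let $r\in\{2,3\}$.
Since $r<p$, a linear form on $U(\tf_S)_r$ which vanishes on $\tf_S$ is a sum of products, each with a factor of weight one.
So every linear form on the degree $r$ part of $\tf_S$ defines an element of $\Pb_r$, and all elements arise in this way.
An affine transformation of $S$ changes $X_S$ by a central term, and so does not change these elements.

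For $\lambda\in\tf_{S\cup\{z\}}$, let $f(\lambda)\in\Lie(S)$ be its first component in \eqref{eq:kohno}, and let $D_\lambda$ be the derivation given by its second component.
Then
\begin{equation}\label{eq:ihara}
f([\lambda,\mu])=[f(\lambda),f(\mu)]+D_\lambda f(\mu)-D_\mu f(\lambda).
\end{equation}
For $x\in F\smallsetminus\{0,1\}$, take $S=\{0,x\}$ and $z=1$.
Let $\ell_r(x)\in\Pb_r$ be defined by the coefficient of $\ad(e_0)^{r-1}e_x$ in $f(\lambda)$.
Modulo the center, exchanging the points $1$ and $x$ replaces $e_0$ by $-e_0-e_x$ and fixes $e_x$.
Hence
\begin{equation}\label{eq:inversion}
\ell_r(1/x)=(-1)^{r-1}\ell_r(x).
\end{equation}

\begin{proposition}\label{prop:span}
For $r\in\{2,3\}$, the elements $\ell_r(x)$ span $\Pb_r$.
\end{proposition}
\begin{proof}
Consider first a set of three points.
In degree $2$, the Lie algebra has the basis $[e_0,e_x]$.
In degree $3$, it has the basis $[e_0,[e_0,e_x]]$, $[e_x,[e_x,e_0]]$.
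By affine invariance, the dual bases give elements of the form $\ell_r(y)$.

In general, by induction on the number of points, it suffices to treat the coefficients of $f$.
A coefficient which involves at most two distinct letters comes from a set of three points.
This leaves the case of $r=3$ and three distinct letters $a,b,c$.
Consider the homomorphism $\tf_{\{a,b,c,z\}}\to\tf_{\{a,b,c\}}$ which is the identity on $\tf_{\{a,b,c\}}$ and sends $e_a,e_b,e_c$ to $t_{bc},t_{ca},t_{ab}$.
It maps $X_{\{a,b,c,z\}}$ to $X_{S'}$, where $S'$ is a triple with differences
\[ (a-b)(c-z),\qquad(b-c)(a-z),\qquad(c-a)(b-z). \]
Such a triple exists because these three elements sum to zero.
The homomorphism sends the basis $[e_a,[e_b,e_c]]$, $[e_b,[e_c,e_a]]$ of the multilinear part to a basis of $\tf_{\{a,b,c\}}$ in degree $3$.
So the remaining coefficients come from $S'$, up to forms already treated.
\end{proof}

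\begin{proof}[Proof of Lemma \ref{lem:cobracket}]
Let $x,y\in F\smallsetminus\{0,1\}$, and take $S=\{0,x,y\}$ and $z=1$.
Define a representation $\chi$ of $\Lie(S)$ by $3\times3$ matrices:
\[ \chi(e_0)=\epsilon_{22},\qquad\chi(e_x)=\epsilon_{12},\qquad\chi(e_y)=\epsilon_{23}. \]
If $x=y$, put $\chi(e_x)=\epsilon_{12}+\epsilon_{23}$ instead.
For $\lambda$ of degree $r\geq2$, the matrix $\chi f(\lambda)$ is strictly upper triangular.
For $r\in\{2,3\}$, its entries $(1,2)$ and $(2,3)$ are $(-1)^{r-1}\ell_r(x)(\lambda)$ and $\ell_r(y)(\lambda)$.
Let $\varphi(\lambda)$ be its entry $(1,3)$.

Let $\lambda$ and $\mu$ have degree at least $2$.
We claim that $\chi(D_\lambda f(\mu))=0$.
The Lie algebra of a two-point set is abelian, so $D_\lambda=0$ if $x=y$.
If $x\neq y$, then for the same reason $D_\lambda$ vanishes both modulo $e_x$ and modulo $e_y$.
Hence $\chi(D_\lambda e_a)\in\Fp\,\epsilon_{13}$ for all $a\in S$.
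The claim follows, since $\epsilon_{13}$ commutes with the image of $\chi$.
By \eqref{eq:ihara}, we get $\chi f([\lambda,\mu])=[\chi f(\lambda),\chi f(\mu)]$.

Extend $\varphi$ to $U(\tf_{S\cup\{z\}})_m$, and consider the resulting element of $\Pb_m$.
Its antisymmetrized coproduct is given by the form $\varphi([\lambda,\mu])$.
For $m=4$, this is
\[ -\ell_2(x)\otimes\ell_2(y)+\ell_2(y)\otimes\ell_2(x). \]
For $m=5$, its component in $\Pb_2\otimes\Pb_3$ is
\[ -\ell_2(x)\otimes\ell_3(y)-\ell_2(y)\otimes\ell_3(x). \]
By \eqref{eq:inversion}, replacing $y$ by $1/y$ changes the sign of the second term only, so we obtain $\ell_2(x)\otimes\ell_3(y)$.
In both cases, Proposition \ref{prop:span} shows that all antisymmetric tensors are reached.
\end{proof}

\end{document}
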